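# The reduction conjecture and the abelian/non-abelian correspondence in genus zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a connected reductive group $G$, with maximal torus $T$, act on a smooth polarized projective variety $X$ without strictly semistable points. We prove that an explicit discrete Fourier transform carries the equivariant Givental cone of $X$ into the Givental cone of the stack $X/\!/G$. For tori this is the reduction conjecture of Iritani and Sanda. We deduce the abelian/non-abelian correspondence conjectured by Ciocan-Fontanine, Kim and Sabbah, and extend it to orbifolds: the genus-zero Gromov–Witten theory of $X/\!/T$ determines that of $X/\!/G$, with arbitrary insertions from all twisted sectors.

## 1. Introduction

Sultani and Webb [SW] use abelianization to compute genus-zero invariants of quotient stacks $V/\!/G$ of vector spaces. Their method reaches the fundamental classes of the Weyl-invariant twisted sectors, and they show that other sectors lie outside its scope. The underlying question, going back to [BCFK, CFKS], is whether the *whole* genus-zero theory of a GIT quotient is determined by that of the abelian quotient. We prove that it is.

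### 1.1. Setting

Let $W$ be the Weyl group of $(G,T)$. Let $A$ be an auxiliary torus, possibly trivial, and put $S=T\times A$. For a rational cocharacter $\kappa$ write $\mathbf e(\kappa)=\exp(2\pi i\kappa)$.

Let $X$ be a smooth connected $G\times A$-variety. We assume that $X$ is *semiprojective*: it is projective over the affine variety $\operatorname{Spec}\mathcal O(X)$, which some cocharacter of $A$ contracts to a point. Projective varieties and representations are examples. Let $L$ be an ample linearized $\mathbb Q$-line bundle with $X^{ss}=X^s\ne\emptyset$ for $G$, and put $X_G=[X^{ss}/G]$.

Everything is $A$-equivariant, and the equivariant parameters of $A$ may be set to zero. Curve classes are taken in rational homology.

### 1.2. The reduction theorem

Let $f=\mathbf J_X(\mathbf t)$ be a point of the equivariant Givental cone of $X$ (see (2.1)). Here $\mathbf t=\sum_a t_a\phi_a$, with formal variables $t_a$ and classes $\phi_a\in H^*_{G\times A}(X)[z]$. For $a,\theta\in\mathbb Q$ put
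$$
C_\theta(x,a)=\frac{\prod_{c\le0,\ c\in\theta+\mathbb Z}(x+cz)}{\prod_{c\le a,\ c\in\theta+\mathbb Z}(x+cz)},\qquad C(x,a)=C_a(x,a).
$$
For $\kappa\in\mathfrak s_{\mathbb Q}$ define $f^\kappa$ by its restrictions to the components $F$ of $X^S$:
$$
f^\kappa|_F=Q^{\beta_F(\kappa)}\prod_x C\big(x,x(\kappa)\big)\cdot f|_F(\lambda+\kappa z).\tag{1.1}
$$
Here $\lambda$ denotes the equivariant parameters, $x$ runs over the equivariant Chern roots of $TX|_F$, and $x(\kappa)$ is the weight of $\kappa$. The class $\beta_F(\kappa)\in H_2^S(X)$ is the image of $\kappa\in H_2(BS)$ under the inclusion of a point of $F$. Finally, put $\Omega_k=\prod_\alpha C(\alpha,\alpha(k))^{-1}$, the product over all roots of $G$.

**Theorem A.** *For $k\in\mathfrak t_{\mathbb Q}$, formula (1.1) defines an equivariant class $f^k$ on $X^{\mathbf e(k)}$. The series*
$$
\mathsf F_G(f)=\sum_{k\in\mathfrak t_{\mathbb Q}}\Omega_k\,f^k\Big|_{X^{ss}},\tag{1.2}
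$$
*with the $k$-th term placed in the sector of $\mathbf e(k)^{-1}$ and degrees pushed forward to $H_2^G(X)$, converges and lies on the Givental cone of $X_G$.*

### 1.3. The abelian/non-abelian correspondence

Suppose now that $X$ is projective and that semistable equals stable for $T$ too. Let $X_T$ be the abelian quotient stack, and let $\rho$ be half the sum of the positive roots. For $h=\mathbf e(k)$, with $\{\cdot\}$ the fractional part, put
$$
\omega_h=\prod_{\alpha>0,\ \alpha(h)=1}\alpha,\qquad \omega=\omega_1,\qquad \epsilon(h)=\exp\Big(\pi i\sum_{\alpha>0}\{\alpha(k)\}\Big).
$$
Lift $\gamma\in H_{CR}(X_G)$ to a $W$-invariant family $\gamma_h\in H_S^*(X^h)$, and set
$$
\phi(\gamma)=\sum_h\epsilon(h)\,\omega_h\,\gamma_h|_{X_T}.
$$
Let $W$ act on $H_{CR}(X_T)$ by $(w*\gamma)_{wh}=(w^{-1}\rho-\rho)(h)\,w\gamma_h$. Then $\phi$ is an isomorphism onto the anti-invariants (Lemma 7.1). For manifold quotients, $*$ is the usual action and $\phi$ is Martin's map, multiplication by $\omega$.

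Let $M_G$ and $M_T$ be the fundamental solutions of the big quantum connections of $X_G$ and $X_T$. In $M_T$ we specialize the Novikov variables by
$$
p(Q^{\tilde\beta})=e^{2\pi i\rho\cdot\tilde\beta}Q^\beta,
$$
where $\beta\in H_2^G(X)$ is the image of $\tilde\beta$.

**Theorem B.** *There is a formal map $\sigma:H_{CR}(X_T)^W\to H_{CR}(X_G)$ such that*
$$
M_T(\tau)\circ\phi=\phi\circ M_G(\sigma(\tau)).\tag{1.3}
$$
*It is given by $M_T(\tau)\omega=\omega+\phi(\sigma(\tau))/z+O(z^{-2})$. Pullback by $\sigma$ is injective on power series, so (1.3) determines every genus-zero descendant invariant of $X_G$.*

**Corollary C.**

1. *The reduction conjecture [I2, Conjecture 1.8] holds.*
2. *The abelian/non-abelian correspondence for Frobenius manifolds [CFKS, Conjecture 3.7.1] holds.*
3. *Let $V$ be a representation with a character for which semistable equals stable for $G$ and $T$, and suppose $V/\!/T$ is proper. Then (1.3) computes all genus-zero invariants of $V/\!/G$, in all twisted sectors, from those of the toric stack $V/\!/T$. The latter are known [CCIT2].*

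### 1.4. Previous results

*The correspondence* was proved for flag manifolds in [CFKS]. For manifold quotients of vector spaces it follows from quasimap theory, as explained in [CLS]. For orbifold quotients of lci affine varieties, [CCK, We, Zh] give abelianized $I$-functions, and [SW] adds the Weyl-invariant twisted directions. Ciocan-Fontanine and Koto [CK] recently proved the correspondence for trivial flag bundles, and a mirror theorem for all flag bundles. They describe the general case as conjectural.

*The reduction conjecture* was known for toric varieties, for projective bundles [IK], for quotients by $\mathbb C^*$ that are fixed divisors [I2], and for highest and lowest $\mathbb C^*$-quotients [GYY]. Pomerleano and Teleman [PT] have announced a related description of the quantum cohomology of monotone quotients.

*The closest general results* use gauged maps. Woodward [Wo] expresses a localized gauged potential of $X$ through the $J$-function of $X_G$ and a quantum Kirwan map. González and Woodward [GW1] compare this with the $\mathfrak g/\mathfrak t$-twisted theory of $X_T$, on the span of Chern characters and after composing with quantum Kirwan maps. They also compare quantum rings at points in the image of those maps. In [GW2] they prove quantum Kirwan surjectivity for toric orbifolds.

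Our theorems require no positivity, no restriction on insertions, and no hypothesis on torus fixed points or on generation of cohomology. The proofs use neither gauged maps nor quasimaps.

### 1.5. Idea of the proof

We prove Theorem A by induction on the degree, simultaneously for all targets $X\times\operatorname{End}(V)^m$, where $G\subset SL(V)$. The quotient of $X\times\operatorname{End}(V)$ contains $X_G$ as a $\mathbb C^*$-fixed component. It also contains $X$ as a fibre over an affine base.

Consider the first error term in Theorem A for this larger quotient, restricted to $X_G$, as a function of the $\mathbb C^*$-parameter $\hbar$. Shift operators show that it has no poles. Localization shows that, as $\hbar\to\infty$, it tends to the error term for $X$. Restriction to the fibre shows that it vanishes at $\hbar=0$.

Shift operators are due to Seidel, Okounkov–Pandharipande and Maulik–Okounkov; we follow Iritani [I1]. The master space in §6.3 is the one used in [I2]. Simplifying stabilizers by blowing up is an idea of Reichstein and Youssin [RY].

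## 2. Conventions and standard facts

### 2.1. Targets and cones

Cohomology has complex coefficients, and odd classes carry odd variables. A *target* is a separated Deligne–Mumford stack $\mathcal Y=[Z/G]$, where $Z$ is a smooth $G\times A$-variety, whose coarse space is projective over an affine variety and is polarized by $L$. The variety $X$ is itself a target, with trivial group and auxiliary torus $S$.

For $a\in A$ of finite order put $I_a\mathcal Y=[\{(y,g):(g,a)y=y\}/G]$. Then
$$
H_A^*(I_a\mathcal Y)=\Big(\bigoplus_{h\in T\times\{a\}}H_S^*(Z^h)\Big)^W.
$$
For $a=1$ this is $H_{CR}(\mathcal Y)$. We write $g_h$ for the component of a class $g$ in the sector of $h^{-1}$.

For an $H_S^*(\mathrm{pt})$-module $H$, let $H(z)\subset H((z^{-1}))$ be the localization of $H[z]$ at all forms $\chi+cz$, with $\chi$ a rational character and $c\in\mathbb Q^\times$. Write $g_+$ for the part of $g$ that is polynomial in $z$.

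The *order* of a monomial $Q^\beta t^I$ is $L\cdot\beta+|I|$. Our series have finitely many terms below any given order. For a series $\mathbf t(z)$ of positive order with coefficients in $H_{CR}(\mathcal Y)[z]$, put
$$
\mathbf J_{\mathcal Y}(\mathbf t)=z+\mathbf t(z)+\sum_{n,\beta}\frac{Q^\beta}{n!}\,\mathrm{ev}_{p*}\Big(\frac{\prod_{i=1}^n\mathrm{ev}_i^*\mathbf t(-\psi_i)}{z-\psi_p}\cap[\overline{\mathcal M}_{0,n+1}(\mathcal Y,\beta)]^{vir}\Big).\tag{2.1}
$$
Here $p$ is the last marking. As in [AGV, CCK], $\mathrm{ev}_{p*}$ is proper pushforward to the rigidified inertia stack, multiplied by the order of the monodromy and followed by inversion. By the localization theorem, the coefficients of (2.1) lie in $H_{CR}(\mathcal Y)(z)$.

The series (2.1) are the points of the Givental cone $\mathcal L_{\mathcal Y}$. Thus a series $g=z+(\text{positive order})$ lies on the cone if and only if its *defect*
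$$
\Phi(g)=g-\mathbf J_{\mathcal Y}(g_+-z)
$$
vanishes. Note that $\Phi(g)_+=0$.

### 2.2. Three facts about cones

**(F1) Base change.** Suppose $\mathcal Y$ maps equivariantly to an affine variety, and the map is smooth over a smooth fixed point $b$. Then
$$
\mathbf J_{\mathcal Y}(\mathbf t)|_{\mathcal Y_b}=\mathbf J_{\mathcal Y_b}(\mathbf t|_{\mathcal Y_b}).
$$
Indeed, stable maps lie in fibres, and in genus zero the absolute and relative virtual classes agree.

**(F2) Restriction to a fixed component** (Givental; Brown [Br]; for stacks see [CCIT2]). Let $A=A'\times\mathbb C^*$, and let $\hbar$ be the parameter of $\mathbb C^*$. Let $F$ be a component of $Z^{\mathbb C^*}$ with normal bundle $N\otimes\hbar$, where $\mathbb C^*$ acts trivially on $N$. Put $\mathcal F=[F/G]$. Define $\mathbf J^{tw}_{\mathcal F}$ by inserting in (2.1) the factor
$$
\hbar^{-c_1(N)\cdot\beta}\,\mathbf c\big(R\pi_*N(-p)\big),\qquad \mathbf c=\prod_{\text{Chern roots }x}(1+x/\hbar)^{-1}.
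$$
Let $\mathrm{age}$ denote the age of $N$ on each sector. *If $g\in\mathcal L_{\mathcal Y}$, then the expansion of $\hbar^{\mathrm{age}}g|_{\mathcal F}$ at $\hbar=\infty$ has the form $\mathbf J^{tw}_{\mathcal F}(\mathbf t')$.*

We recall the proof. Apply virtual localization [GP] to $g|_{\mathcal F}$. If the component carrying $p$ leaves $\mathcal F$, then $\psi_p$ has nonzero $\mathbb C^*$-weight. The contribution then expands in $\hbar^{-1}$ with coefficients polynomial in $z$, and we add it to the input. Every other fixed map is a stable map to $\mathcal F$ with markings and such trees attached. It is weighted by the inverse Euler class of $R\pi_*N(-p)\otimes\hbar$. By Riemann–Roch this complex has rank
$$
c_1(N)\cdot\beta+\mathrm{age}(\text{output})-\sum\mathrm{age}(\text{inputs}),
$$
which gives the stated powers of $\hbar$.

**(F3) Quantum Riemann–Roch** ([CG], in its equivariant form). In (F2), suppose $\mathcal F$ is a variety and $N$ is a line bundle with $c_1(N)=\eta$. Then the twisted cone is $\Delta(\eta)\mathcal L_{\mathcal F}$, where $\mathcal L_{\mathcal F}$ has Novikov variables $\hbar^{-\eta\cdot\beta}Q^\beta$. Here $\Delta\in1+\hbar^{-1}\mathbb Q[\eta,z^{\pm1}][[\hbar^{-1}]]$ satisfies
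$$
\Delta(0)=1,\qquad \Delta(\eta)=(1+\eta/\hbar)\,\Delta(\eta-z).\tag{2.2}
$$
In this statement inputs may have a term of order zero, provided it is $O(\hbar^{-1})$.

### 2.3. Facts about the action

If $F\subset X$ is smooth, closed and $S$-invariant, the Białynicki-Birula decomposition shows that $H_S^*(F)$ is free over $H_S^*(\mathrm{pt})$ and injects into $H_S^*(F^S)$.

Let $\mu(x,\kappa)$ be the weight of $\kappa$ on $L$ at $\lim_{s\to0}s^\kappa x$, and put $\mu=+\infty$ if there is no limit. Only finitely many functions $\mu(x,\cdot)$ occur, and each is convex and piecewise linear on a rational polyhedral cone. A point $x$ is stable if and only if $\mu(gx,k)>0$ for all $g\in G$ and $0\ne k\in\mathfrak t_{\mathbb Q}$. It is semistable if and only if the weak inequalities hold [GHH]. Finiteness has two consequences.

**(G1)** For fixed $j\in\mathfrak a_{\mathbb Q}$ and $d\in\mathbb Q$, the set of $k$ such that $\mu(x,(k,j))\le d$ for some stable $x$ is bounded. Indeed, it lies in a finite union of polyhedra with trivial recession cones.

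**(G2)** Let $X'\to X$ be projective and equivariant. Give $X'$ an ample linearization that is a sufficiently small perturbation of the pullback of $L$. Then the stable and semistable loci of $X'$ both equal the preimage of $X^{ss}$.

## 3. Shifts

The definition of $C_\theta$ gives
$$
C_\theta(x,a+b)=C_\theta(x,a)\,C_{\theta-a}(x+az,b).\tag{3.1}
$$

Let $\mathcal Y=[Z/G]$ be a target. Let $\kappa\in\mathfrak s_{\mathbb Q}$, let $h\in S$ have finite order, and let $F$ be a component of $Z^h\cap Z^\kappa$.

Since $\kappa$ acts trivially on $F$, the substitution $\chi\mapsto\chi+\chi(\kappa)z$ on characters extends to an automorphism $e^{z\partial_\kappa}$ of $H_S^*(F)[z]$. This automorphism fixes the classes that are equivariant for $S$ modulo the image of $\kappa$. The forms $\chi+cz$ with $(\chi(\kappa),c)\ne(0,0)$ are non-zero-divisors in $H_S^*(F)[z]$. Inverting them gives a ring $H_S^*(F)(z)_\kappa\supset H_S^*(F)(z)$ on which $e^{z\partial_\kappa}$ acts. In this ring put
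$$
\mathbf C_{h,\kappa}=\prod_xC_{\theta_x}\big(x,x(\kappa)\big)\Big/\prod_\alpha C_{\theta_\alpha}\big(\alpha,\alpha(\kappa)\big).
$$
Here $x$ runs over the Chern roots of $TZ|_F$, $\alpha$ runs over the roots of $G$, and $h$ acts on the corresponding line by $e^{2\pi i\theta}$.

**Definition 3.1.** Let $g$ be a series with coefficients in $H_{CR}(\mathcal Y)(z)$, and let $j\in\mathfrak a_{\mathbb Q}$. A *$j$-shift* of $g$ is a series $g^j$, with coefficients in $H_A^*(I_{\mathbf e(j)}\mathcal Y)(z)$ and degrees in equivariant homology, that has the following two properties.

* **(S1)** It vanishes outside the closed locus where $\lim_{s\to0}s^jy$ exists in the coarse space.
* **(S2)** For all $\kappa=(\nu,j)$, all $h\in T\times\{\mathbf e(j)\}$, and all components $F$ of $Z^h\cap Z^\kappa$,
$$
g^j_h|_F=Q^{\beta_F(\kappa)}\,\mathbf C_{h,\kappa}\;e^{z\partial_\kappa}\big(g_{h\mathbf e(-\kappa)}|_F\big).
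$$

These conditions are linear in $(g,g^j)$.

**Proposition 3.2.** *Every point $g=\mathbf J_{\mathcal Y}(\mathbf t)$ has a $j$-shift. The coefficient of $Q^\beta$ in it is supported on a closed set on which $\mu(y,j)\le L\cdot\beta$.*

*Proof.* Let $r\ge1$ be minimal with $rj$ integral, and put
$$
E=[(\mathcal Y\times(\mathbb C^2\setminus0))/\mathbb C^*],\qquad s\cdot(y,u,v)=(s^{rj}y,s^ru,sv).
$$
This stack fibres over $\mathbb P(r,1)$. The fibre over $0=\{u=0\}$ is $\mathcal Y$, and the fibre over $\infty=\{v=0\}$ is $[\mathcal Y/\mu_r]$. Let a further torus $\mathbb C^*_z$ scale $v$, and let $z$ be its weight on the tangent line at $0$. It acts trivially on the fibre over $\infty$. We use the map $E\to[\mathcal Y/A]$ to define degrees of curves and to pull $\mathbf t$ back to the fibre over $0$.

Consider genus-zero twisted stable maps to $E$ of degree one over the coarse line, with markings $p_1,\dots,p_n,p$. Let $\mathcal M$ be the locus of $\mathbb C_z^*$-fixed maps for which $p$ lies over $\infty$, while the $p_i$ and all vertical components lie over $0$. It is open and closed in the fixed locus.

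If such a map takes the value $y$ at $p$, its horizontal component is $u\mapsto u^jy$. Hence $y$ has a limit, and the $L$-degree of the map is at least $\mu(y,j)$. Moreover $y$ determines the induced section of the bundle with fibre $\operatorname{Spec}\mathcal O(\mathcal Y)$. The space of stable maps is proper over the space of such sections, so $\mathrm{ev}_p$ is proper on $\mathcal M$. Define
$$
g^j=z\sum_{n,\beta}\frac{Q^\beta}{n!}\,\mathrm{ev}_{p*}\frac{\prod_i\mathrm{ev}_i^*\mathbf t(-\psi_i)\cap[\mathcal M]^{vir}}{\mathrm{Eu}(N^{vir})}.
$$
As in (2.1), the pushforward is normalized so that a family parametrized by a component of $I_{\mathbf e(j)}\mathcal Y$ pushes forward to $1$. Property (S1) and the support statement follow from what we have just said.

To prove (S2), apply virtual localization for the subtorus generated by $j$. A fixed map contributing to $g^j_h|_F$ has as its horizontal component the constant section through a point of $F$, for the orbifold $S$-bundle of degree $\kappa$ with monodromy $h$ at $\infty$. These sections are parametrized by the corresponding fixed component of $I_{\mathbf e(j)}\mathcal Y$. Their monodromy at $0$ is $(h\mathbf e(-\kappa))^{-1}$.

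Over $0$ there is nothing, a single marking, or an arbitrary $j$-fixed stable map. Moving the special point contributes $1/z$. Smoothing the node contributes $1/(z-\psi)$ times the order of the node, which is the factor included in $\mathrm{ev}_{p*}$ in (2.1). With the prefactor $z$, the three cases therefore give the three terms of (2.1), in the component $h\mathbf e(-\kappa)$ and restricted to $F$. A character $\chi$ over $0$ equals $\chi+\chi(\kappa)z$ in terms of classes over $\infty$. This accounts for $e^{z\partial_\kappa}$.

It remains to account for the horizontal component, whose degree is $\beta_F(\kappa)$. A Chern root $x$ of $TZ-\mathfrak g$ with $a=x(\kappa)\ne0$ gives a line bundle of degree $a$ and age $\{\theta_x\}$ at $\infty$. Its cohomology has weights $x+cz$ with $c\in\theta_x+\mathbb Z$, where $0\le c\le a$ for $H^0$ and $a<c<0$ for $H^1$. Restricting the pushforward to $F$ contributes a further factor $x$ when $\theta_x\in\mathbb Z$. The product is $C_{\theta_x}(x,a)$. ∎

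Applied to $X$ with the torus $S$, the proposition shows that (1.1) defines a series $f^\kappa$ with coefficients in $H_S^*(X^{\mathbf e(\kappa)})(z)$.

## 4. The Fourier transform and its shifts

Pairing each root with its negative gives, for $h=\mathbf e(k)$,
$$
\epsilon(h)\,\omega_h\,\Omega_k=e^{2\pi i\rho(k)}\prod_{\alpha>0}\big(\alpha+\alpha(k)z\big).\tag{4.1}
$$
Thus $\omega_h\Omega_k$ is a polynomial. Since $f$ is $W$-invariant, we also have $w(\Omega_kf^{(k,j)})=\Omega_{wk}f^{(wk,j)}$ once degrees are pushed to $H_2^{G\times A}(X)$.

Let $G_h$ be the identity component of the centralizer of $h$, and let $W_h$ be its Weyl group. The operator
$$
\partial_h=\omega_h^{-1}\sum_{w\in W_h}\operatorname{sgn}(w)\,w
$$
is, up to sign, integration over the flag variety of $G_h$. It is therefore defined on the $S$-equivariant cohomology of any $G_h\times A$-space, and it commutes with restriction to invariant subspaces.

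The sum of $\Omega_kf^{(k,j)}$ over a $W_h$-orbit is a multiple of $\partial_h(\omega_h\Omega_kf^{(k,j)})$. So it has no poles along the roots, and each of its coefficients vanishes on any $G\times A$-invariant open set where the corresponding coefficient of $f^{(k,j)}$ vanishes. Summing over these orbits before restricting, we define
$$
I^j=\sum_{k\in\mathfrak t_{\mathbb Q}}\Omega_kf^{(k,j)}\Big|_{X^{ss}},\qquad I=I^0=\mathsf F_G(f).
$$

**Proposition 4.1.** *These sums converge, $I=z+(\text{positive order})$, and $I^j$ is a $j$-shift of $I$.*

*Proof.* Consider terms of order at most $d$. By Proposition 3.2, $k$ contributes only if $\mathbf e(k,j)$ fixes a stable point $x$ with $\mu(x,(k,j))\le d$. Such $k$ are bounded by (G1). Their denominators are bounded because stable points have finite stabilizers of bounded order. This proves convergence.

If $j=0$ and $k\neq0$, then $\mu(x,k)>0$ on $X^{ss}$, so the corresponding terms have positive order.

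If $s^{(k,j)}x$ has a limit, then the image of $x$ in $\operatorname{Spec}\mathcal O(X)^G$ has a limit under $s^j$. This proves (S1).

For (S2), let $\kappa=(\nu,j)$, let $h=\mathbf e(\kappa+k)$, and let $F$ be a component of $X^h\cap X^\kappa$. We claim that
$$
\Omega_{\nu+k}f^{\kappa+k}|_F=Q^{\beta_F(\kappa)}\,\mathbf C_{h,\kappa}\,e^{z\partial_\kappa}\big(\Omega_kf^k|_F\big).\tag{4.2}
$$
By §2.3 it suffices to check this on $F^S$. There it is (3.1), applied to the Chern roots of $TX$ and to the roots of $G$.

Now sum (4.2) over an orbit of the Weyl group of the connected centralizer of the pair $(h,\kappa)$ in $G$. This group acts on $F$. As above, the summation removes the poles along roots with $\alpha(\nu)=0$, and the other roots are invertible in $H_S^*(F)(z)_\kappa$. We may therefore restrict to $F\cap X^{ss}$. Summing over all orbits gives (S2). ∎

## 5. Removing poles

Keep the notation of (F2). Call $\mathcal F=[F/G]$ *extremal* if $\mathbb C^*$ acts trivially on $L|_F$ and, for every $\nu\in\mathfrak t_{\mathbb Q}$, the cocharacter $(\nu,1)$ has negative weight on $L$ at every point of $Z^{(\nu,1)}\setminus F$.

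**Lemma 5.1.** *Let $\mathcal F$ be extremal. Suppose $g$ has a $j$-shift for every rational cocharacter $j\in\mathbb Q$ of $\mathbb C^*$. Suppose also that the restriction of $g$ to every $\mathbb C^*$-fixed component of $I_1\mathcal Y$ not lying over $\mathcal F$ has order at least $d$. Then every coefficient of $g|_{\mathcal F}$ of order at most $d$ is a polynomial in $\hbar$.*

*Proof.* Let $u(\hbar,z)$ be such a coefficient. In each cohomological degree of $H^*_{A'}(I_1\mathcal F)$, it is a rational function with poles only along $z=0$ and along lines $\hbar=jz$ with $j\in\mathbb Q^\times$. We must exclude these lines.

Let $u^j$ be the corresponding coefficient of $g^j$. It has the same order as $u$. By (S2) for $\kappa=(0,j)$,
$$
u^j|_{\mathcal F}=\prod_{x}C_{\theta_x}(x+\hbar,j)\cdot u(\hbar+jz,z),\tag{5.1}
$$
where $x$ runs over the Chern roots of $N$. The left side has no pole at $\hbar=0$. If $j>0$, the product is a unit in $H(z)$, so $u$ has no pole at $\hbar=jz$.

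Let $j<0$. The product in (5.1) is now a unit times the Euler class of the normal bundle of $I_{\mathbf e(j)}\mathcal F$ in $I_{\mathbf e(j)}\mathcal Y$. So it suffices to show that $u^j$ is pushed forward from $I_{\mathbf e(j)}\mathcal F$.

On any other fixed component, (S2) with $\kappa=j(\nu,1)$ raises orders strictly, by extremality. Hence $u^j$ vanishes on all other fixed components.

By (S1), $u^j$ is supported on the locus of points having a limit as $s\to\infty$. This locus is filtered by Białynicki-Birula cells, which are affine bundles over the fixed components (see [AHR, §5] for Deligne–Mumford stacks). The normal weights along $\mathcal F$ are positive. So the cells over $\mathcal F$ are the components of $I_{\mathbf e(j)}\mathcal F$ themselves, and they are closed.

We remove the other cells one at a time, starting from an open one. On the complement of the remaining cells, $u^j$ is the pushforward of a class $\xi$ on the open cell. Its restriction to the fixed component of that cell is $\xi$ times an Euler class with nonzero $\mathbb C^*$-weights. That restriction vanishes, so $\xi=0$. Hence $u^j$ is supported on the remaining cells. At the end only $I_{\mathbf e(j)}\mathcal F$ remains. ∎

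## 6. Proof of Theorem A

We must show that $\Phi(I)=0$. Each coefficient of $\Phi(I)$ is a finite sum that depends on $L$ only through $X^{ss}$. In §§6.1–6.2 we assume that $X\setminus X^{ss}$ is a simple normal crossing divisor $\bigcup D_i$. We remove this assumption in §6.3.

### 6.1. A sequence of targets

Choose an embedding $G\subset SL(V)$ and put $R=\operatorname{End}(V)$. Let $T'$ be a second copy of $T$, and let $G\times T'\times\mathbb C^*$ act on $R$ by $(g,t',s)\cdot B=s\,gBt'^{-1}$. Put
$$
X_m=X\times R^m,\qquad A_m=A\times(T'\times\mathbb C^*)^m.
$$
Each $X_m$ is semiprojective, and we polarize it by the pullback of $L$.

**Lemma 6.1.** *After a small perturbation of $L$ that preserves $X^{ss}$, no $X_m$ has strictly semistable points.*

*Proof.* The set of $T$-weights of $R^m$ does not depend on $m\geq1$. So the $T$-stabilizers of the points of all the $X_m$ form a finite set of subgroups.

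Suppose $X_m$ has a strictly semistable point. Then some semistable point $(x,B_1,\dots,B_m)$ has a $T$-stabilizer with nontrivial identity component $T_0$, and $T_0$ acts trivially on $L_x$. There are finitely many possibilities for $T_0$ and for the component of $X^{T_0}$ containing $x$.

In each case $T_0$ acts nontrivially on some $\mathcal O(D_i)_x$. Otherwise $X^{T_0}$ would be transverse at $x$ to every $D_i$ through $x$. It would then meet the stable locus, which is impossible.

So triviality of the $T_0$-action on $(L+\sum\varepsilon_iD_i)_x$ is a proper affine-linear condition on $\varepsilon$. A small generic rational $\varepsilon$ avoids these finitely many conditions, and it preserves $X^{ss}$ by (G2). ∎

Fix this $L$. By (F1), the pullback of $f$ is the point $\mathbf J_{X_m}(\mathbf t)$. Let $I_m$ be its Fourier transform.

The orders of the elements of $T$ that fix a stable point of some $X_m$ are bounded independently of $m$. Hence the orders of all monomials in all the $\Phi(I_m)$ lie in a single discrete set $\frac1e\mathbb Z_{>0}$. By induction on the order, the next proposition shows that $\Phi(I_m)=0$ for every $m$.

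### 6.2. The induction step

**Proposition 6.2.** *If $\Phi(I_{m+1})$ has order at least $d$, then $\Phi(I_m)$ has order greater than $d$.*

*Proof.* Rename $X_m,A_m,I_m$ as $X,A,I$. Put
$$
\mathcal Y=(X\times R)_G,\qquad I^+=I_{m+1},\qquad J=\mathbf J_{\mathcal Y}\big((I^+)_+-z\big),\qquad \delta=I^+-J=\Phi(I^+).
$$
Let $\hbar$ be the parameter of the $\mathbb C^*$ that scales $R$. The open substack $[(X^{ss}\times R)/G]\subset\mathcal Y$ is a vector bundle $N\otimes\hbar$ over $X_G$. The bundle $\det N$ is trivial, because $G\subset SL(V)$.

*Step 1: no poles.* The fixed component $X_G\subset\mathcal Y$ is extremal. To see this, let $(x,B)$ be a stable point fixed by $(\nu,1)$, with $B\ne0$. Then $\nu\ne0$, and $s^{-\nu}(x,B)\to(x,0)$ as $s\to0$. By stability, $\nu$ has negative weight on $L_x$.

By Propositions 3.2 and 4.1, $\delta$ has all shifts. So Lemma 5.1 shows that the coefficients of $\delta|_{X_G}$ of order at most $d$ are polynomials in $\hbar$. They contain only negative powers of $z$, since $\delta_+=0$.

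*Step 2: the limit $\hbar\to\infty$.* By (1.1), $I^+|_{X_G}$ is obtained from $I$ by multiplying the $k$-th term by
$$
\prod_\xi C\big(\xi+\hbar,\xi(k)\big)=\hbar^{-\sum_\xi\lceil\xi(k)\rceil}\big(1+O(\hbar^{-1})\big),
$$
where $\xi$ runs over the $T\times T'$-weights of $R$. Since $\sum_\xi\xi(k)=0$, the integer $\sum_\xi\lceil\xi(k)\rceil$ is the age of $N$ on the sector of $\mathbf e(k)^{-1}$. Hence
$$
g:=\hbar^{\mathrm{age}}I^+|_{X_G}=I+O(\hbar^{-1}).
$$

By (F2), the series $g':=\hbar^{\mathrm{age}}J|_{X_G}$ satisfies $g'=\mathbf J^{tw}(g'_+-z)$. By Step 1, $g_+=g'_+$ through order $d$. Therefore, through order $d$,
$$
\hbar^{\mathrm{age}}\delta|_{X_G}=g-g'=g-\mathbf J^{tw}(g_+-z)=\Phi(I)+O(\hbar^{-1}).
$$
The last equality holds because $c_1(N)=0$, so that the twisting factor is $1+O(\hbar^{-1})$. The left side is polynomial in $\hbar$. We conclude that
$$
\hbar^{\mathrm{age}}\delta|_{X_G}=\Phi(I)\qquad\text{through order }d.\tag{6.1}
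$$

The right side of (6.1) is independent of $\hbar$ and of the parameters of $T'$. On a twisted sector the age is positive, because $R$ is faithful. There the left side is divisible by $\hbar$, so both sides vanish. It remains to treat the untwisted sector.

*Step 3: the value at $\hbar=0$.* Set $\hbar=0$. The open set $X\times GL(V)\subset X\times R$ consists of stable points, since no nontrivial cocharacter of $G$ has a limit at any of its points. Over $GL(V)/G$, the map $\mathcal Y\to R/\!/G$ is thus a bundle with fibre $X$. The identity coset is fixed by $T'$, and $T'$ acts on the fibre over it as $T$ acts on $X$.

By (S1), the terms of $I^+$ with $k\ne0$ vanish on $X\times GL(V)$. So $I^+$ restricts to $f$ on this fibre. By (F1), $J$ restricts to $\mathbf J_X(f_+-z)=f$. Hence $\delta$ vanishes on the fibre.

On the other hand, (6.1) says that through order $d$ the untwisted part of $\delta$ on the vector bundle $[(X^{ss}\times R)/G]$ is the pullback of $\Phi(I)$. This bundle meets the fibre in $X^{ss}$. So through order $d$ the untwisted part of $\Phi(I)$ lies in the kernel of
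$$
H^*_{G\times A}(X^{ss})\to H^*_{T\times A}(X^{ss}).
$$
This map is injective. ∎

### 6.3. Blowing down

By equivariant principalization [Ko, Chapter 3], a sequence of blow-ups with smooth invariant centres over the unstable locus turns that locus into a simple normal crossing divisor. By (G2), each blow-up can be polarized so that the stable locus is unchanged. So the following proposition completes the proof of Theorem A.

**Proposition 6.3.** *Let $\tilde X$ be the blow-up of $X$ along a smooth invariant centre $\Sigma\subset X\setminus X^{ss}$. If Theorem A holds for $\tilde X$, then it holds for $X$.*

*Proof.* Let $\hat X=\mathrm{Bl}_{\Sigma\times0}(X\times\mathbb A^1)$, and let an extra $\mathbb C^*$, with parameter $\hbar$, scale $\mathbb A^1$. Polarize $\hat X$ as in (G2), so that $\hat X_G=X_G\times\mathbb A^1$. Put $\hat f=\mathbf J_{\hat X}(\mathbf t)$ and $\hat I=\mathsf F_G(\hat f)$.

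The only $\mathbb C^*$-fixed component of $\hat X_G$ is $X_G\times0$. By Proposition 4.1 and Lemma 5.1, every coefficient of $\hat I$ is a polynomial in $\hbar$. Restricting to $X\times\{1\}$ and using (F1) and (S2), we find that $\hat I|_{\hbar=0}=\mathsf F_G(f)$. It therefore suffices to show that the expansion of $\hat I$ at $\hbar=\infty$ lies on $\mathcal L_{X_G}$.

The proper transform $\tilde X\subset\hat X$ of $X\times0$ is a fixed divisor. Its normal bundle has first Chern class $\eta+\hbar$, where $-\eta$ is the class of the exceptional divisor of $\tilde X$. By (F2) and (F3),
$$
\hat f|_{\tilde X}=\Delta(\eta)\,\tilde f,
$$
where $\tilde f$ is a $W$-invariant point of $\mathcal L_{\tilde X}$ with Novikov variables $\hbar^{-\eta\cdot\beta}Q^\beta$. Theorem A is an identity of formal power series in the input, so it applies to $\tilde f$.

Consider a component of $\tilde X^{\mathbf e(k)}$ that meets $X^{ss}$. The element $\mathbf e(k)$ acts trivially on the normal bundle of $\tilde X$ along it. So $a=\eta(k)$ is an integer at each of its $S$-fixed points, and (2.2) gives
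$$
C(\eta+\hbar,a)\,\Delta(\eta+az)=\hbar^{-a}\Delta(\eta).
$$
Substituting in (1.1), we obtain $\hat f^k=\Delta(\eta)\tilde f^k$ on this component. The factor $\hbar^{-a}$ is absorbed by the rescaled Novikov variable.

Finally, $\eta$ vanishes on $X^{ss}$. So there $\Delta(\eta)=1$, and the Novikov variables of $X_G$ are not rescaled. Thus $\hat I=\mathsf F_G(\tilde f)\in\mathcal L_{X_G}$. ∎

## 7. Proof of Theorem B

From now on $X$ is projective. For a proper target put
$$
M(\tau)\gamma=\partial_\gamma\mathbf J(\tau)=\gamma+O(z^{-1}).
$$
We use the following standard properties (see [CCIT1, Appendix B]).

* The operator $M$ satisfies $z\partial_\xi M=M\circ(\xi\star_\tau)$ and $(M(-z)a,M(z)b)=(a,b)$.
* Every point of the cone has the form $zM(\tau)v_0$, with $v_0=1+(\text{positive order})$ polynomial in $z$.
* The tangent space at that point is $M(\tau)H_{CR}[z]$. It projects isomorphically to $H_{CR}[z]$ under $(\cdot)_+$.

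### 7.1. The classical correspondence

**Lemma 7.1.** *The map $\phi$ is a well-defined isomorphism from $H_{CR}(X_G)$ onto the anti-invariant part of $H_{CR}(X_T)$.*

*Proof.* By Kempf's theorem [Ke], an unstable point fixed by $h$ is destabilized by a cocharacter of $G_h$. So $X^h\cap X^{ss}$ is the semistable locus of $G_h$ on $X^h$.

Kirwan surjectivity [Ki] and Martin's theorem ([Ma], including its orbifold version; see also [CFKS, §3.1]) now apply to $X^h$. They say that lifting a class and multiplying by $\omega_h$ identifies $H^*(X^h/\!/G_h)$ with the $W_h$-anti-invariant part of $H^*(X^h/\!/T)$.

On this summand the action $*$ of $W_h$ is the usual one. Applying $w$ to (4.1) gives
$$
w*(\epsilon(h)\omega_h)=\operatorname{sgn}(w)\,\epsilon(wh)\,\omega_{wh}.
$$
Now sum over $h$ and take $W$-invariants on the source. ∎

### 7.2. The Fourier transform reaches every sector

Let $t$ range over a finite-dimensional subspace of $H^*_{G\times A}(X)$, and put $f=\mathbf J_X(t)$. Let $\Lambda$ be the ring of series in $t$ and $Q^\beta$, for $\beta\in H_2^G(X;\mathbb Q)$, where we now allow terms of negative order. All modules below are extended to $\Lambda$ and completed.

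By Theorem A for $G$ and for $T$, the series $\mathsf F_G(f)$ and $p\mathsf F_T(f)$ lie on the cones of $X_G$ and $X_T$. Write the tangent spaces at $f$ and at these two points as
$$
\mathcal T_X=M_X(t)H_S^*(X)[z],\quad \mathcal T_G=M_G(\sigma_t)H_{CR}(X_G)[z],\quad \mathcal T_T=M_T(\tau_t)H_{CR}(X_T)[z].
$$
Differentiating Theorem A gives $\Lambda[z]$-linear maps
$$
\mathsf F_G:\mathcal T_X^W\to\mathcal T_G,\qquad p\mathsf F_T:\mathcal T_X\to\mathcal T_T.
$$
The second is $W$-equivariant for the action $*$, because $e^{2\pi i(\rho(wk)-\rho(k))}=(w^{-1}\rho-\rho)(\mathbf e(k))$.

**Proposition 7.2.** *The map $p\mathsf F_T:\mathcal T_X\to\mathcal T_T$ is surjective.*

*Proof.* Let $h=\mathbf e(k_0)$ and $\gamma\in H_S^*(X^h)$. By Kirwan surjectivity and completeness, it suffices to find $v\in\mathcal T_X$ whose image is $\gamma|_{X_T}+(\text{positive order})$.

Let $\Gamma=\langle h\rangle$ and $\mathcal Y=[X/\Gamma]=[(X\times T/\Gamma)/T]$, with auxiliary torus $S$. Regard $t$ as an untwisted class on $\mathcal Y$, and put $g=M_{\mathcal Y}(t)\gamma$. The monodromies of a genus-zero map multiply to $1$. So $g$ has coefficients in $H_S^*(X^h)(z)$, and $g=\gamma+(\text{positive order})$.

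Differentiating Proposition 3.2 gives shifts $g^k$ with coefficients in $H_S^*(X^{h\mathbf e(k)})(z)$. Put $v=g^{-k_0}$, which is a class on $X$. Checking on $X^S$ with (3.1), we find that $v^k=g^{k-k_0}$. Therefore
$$
\mathsf F_T(v)=\sum_kg^k|_{X_T}=\gamma|_{X_T}+(\text{positive order}).
$$
The terms with $k\ne0$ have positive order by the support statement in Proposition 3.2.

It remains to show that $v$ is a tangent vector. This is the usual intertwining property of shift operators [I1], and we recall the argument. Take the stack $E$ of Proposition 3.2 for $\mathcal Y$ and $j=-k_0$. It is proper. Consider its invariants in section classes with the insertion $\gamma$ over $0$, an insertion $b\in H_S^*(X)$ over $\infty$, and any number of insertions of the pullback of $t$. These invariants are polynomial in $z$.

Localize with respect to $\mathbb C_z^*$. The horizontal component and everything over $0$ contribute $v(z)$. The monodromy at $\infty$ acts trivially on $X$, so the trees over $\infty$ contribute $M_X(t,-z)b$. Up to a nonzero constant, the generating series is therefore the pairing $(v(z),M_X(t,-z)b)$ on $X$. This is polynomial in $z$ for every $b$, so $M_X(t)^{-1}v$ is polynomial in $z$. After applying $p$ to the Novikov variables, we have $v\in\mathcal T_X$. ∎

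### 7.3. The quantum correspondence

Let $v\in\mathcal T_X^W$. By (1.1), $(\omega v)^k=\prod_{\alpha>0}(\alpha+\alpha(k)z)\,v^k$. Together with (4.1), this gives
$$
\phi(\mathsf F_Gv)=p\mathsf F_T(\omega v).
$$
The anti-invariant part of $\mathcal T_X$ is $\omega\mathcal T_X^W$. By Proposition 7.2, $\mathcal T_T$ is $W$-stable, and its anti-invariant part satisfies
$$
\mathcal T_T^{\,\mathrm{anti}}=\phi\big(\mathsf F_G\mathcal T_X^W\big)\subset\phi(\mathcal T_G).
$$
By Lemma 7.1, both outer spaces project isomorphically to $H_{CR}(X_T)^{\mathrm{anti}}[z]$. So they are equal. It follows that $\mathsf F_G:\mathcal T_X^W\to\mathcal T_G$ is surjective, and that
$$
M_T(\tau_t)\circ\phi=\phi\circ M_G(\sigma_t).\tag{7.1}
$$
Since $\mathcal T_T$ is $W$-stable, $M_T(\tau_t)$ commutes with $W$. Applying it to $1$ shows that $\tau_t$ is $W$-invariant.

**Lemma 7.3.** *If the space of parameters $t$ is large enough, the substitutions $\tau=\tau_t$ and $\sigma=\sigma_t$ are injective on power series on $H_{CR}(X_T)^W$ and on $H_{CR}(X_G)$, respectively.*

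*Proof.* Write $\mathsf F_G(f)=zM_G(\sigma_t)v_0$ and differentiate in a direction $b\in H^*_{G\times A}(X)$. This gives
$$
M_G(\sigma_t)^{-1}\,\mathsf F_G\big(M_X(t)b\big)\equiv(\partial_b\sigma_t)\star v_0\pmod z.
$$
At $t=0$ the left sides span $H_{CR}(X_G)$ over the Novikov ring with its monomials inverted, because $\mathsf F_G$ is surjective. Finitely many $b$ suffice: take preimages of a basis and discard their terms of positive order. Multiplication by $v_0$ is invertible. So the Jacobian of $\sigma_t$ at $t=0$ is surjective over the fraction field of the coefficient ring, which is a domain.

Translation by $\sigma_0$ is an automorphism of the ring of power series, since $\sigma_0$ has positive order. After this translation, injectivity follows from the formal inverse function theorem over the fraction field.

The same argument applies to $\tau_t$, using the surjection $\mathcal T_X^W\to\mathcal T_T^W$. ∎

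Now define $\sigma(\tau)$ by requiring $\phi(\sigma(\tau))$ to be the anti-invariant part of the $z^{-1}$-coefficient of $M_T(\tau)\omega$. Applying (7.1) to $1$ gives $\sigma(\tau_t)=\sigma_t$. So (1.3) holds after the substitution $\tau=\tau_t$, and by Lemma 7.3 it holds identically.

Pullback by $\sigma$ is injective, because pullback by $\sigma_t$ is. Also $H_2(X_G;\mathbb Q)\to H_2^G(X;\mathbb Q)$ is injective, by Kirwan surjectivity. Hence (1.3) determines $M_G$, and with it the cone of $X_G$. This proves Theorem B. ∎

### 7.4. Proof of Corollary C

(1) Let $G=T$ act freely on $X^{ss}$. Then only integral $k$ contribute to (1.2), and $\mathsf F_T(\mathbf J_X(t))$ is the series of [I2, Conjecture 1.8]. It lies on the cone by Theorem A. Proposition 4.1 applies to every $L$ in the GIT chamber, so the series is supported on the dual cone of that chamber, as the conjecture also requires.

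(2) Differentiating (1.3) in a $W$-invariant direction $\xi$ gives
$$
\xi\star_\tau\phi(\gamma)=\phi\big(d\sigma(\xi)\star_{\sigma(\tau)}\gamma\big),\qquad \xi\star_\tau\omega=\phi\big(d\sigma(\xi)\big).
$$
For manifold quotients, $\sigma$ reduces modulo $Q$ to Martin's surjection. It therefore restricts to a formal isomorphism on any subspace of $H^*(X_T)^W$ that lifts $H^*(X_G)$.

The second identity says that $\sigma$ gives flat coordinates for the Frobenius structure which [CFKS] induce from the primitive section $\omega$. The first identifies the products. Martin's integration formula identifies the metrics, once $\omega$ is normalized as in [CFKS]. Homogeneity of $\sigma$ identifies the Euler fields. This is their conjecture.

(3) Since $V/\!/T$ is proper, some cocharacter is positive on all the weights of $V$. Take $X=\mathbb P(V\oplus\mathbb C)$, linearized by $\mathcal O(n)$ twisted by the given character. For $n\gg0$, the criterion of §2.3 shows that the hyperplane at infinity is unstable and that the stable loci for $G$ and $T$ are those of $V$. Now apply Theorem B. ∎
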